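# A coarse Hanani–Tutte theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a connected locally finite graph is quasi-isometric to a planar graph if and only if its mod 2 van Kampen class vanishes outside a bounded neighbourhood of the diagonal. The least radius of such a neighbourhood equals, up to an absolute factor, the least distortion of an embedding into a planar graph. This distortion can therefore be approximated within a constant factor in polynomial time. We also prove the coarse Kuratowski conjecture for locally finite graphs whose cycle space is generated by cycles of bounded length.

## 1. Introduction

Throughout, G is a connected locally finite graph with path metric d. Its *planar distortion* pd(G) is the infimum of the D ≥ 1 for which V(G) maps into a planar graph H with positive edge lengths so that d ≤ d_H ≤ Dd. Which graphs have small planar distortion, and can they be recognised efficiently?

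A *k-fat model* of a graph J assigns a connected vertex set of G to each vertex and each edge of J. The set of an edge must meet the sets of its ends, and all other pairs of sets must be at distance at least k. The *coarse Kuratowski conjecture* of Georgakopoulos and Papasoglu [GP] says that excluding fat K₅ and K₃,₃ forces G to be quasi-isometric to a planar graph.

**Previous results.**

- The analogous statement holds for K₄ [AJKW] and K₂,ₜ [ADG1]. It fails for K₆ and K₄,₄ [ADG2].
- MacManus [M1] proved the conjecture for finitely presented groups. Albrechtsen [A] asks whether it holds whenever the cycle space is generated by cycles of bounded length.
- String graphs have bounded planar distortion [D, CCTZ]. Georgakopoulos and Molinari [GM] used this to describe operations that generate all graphs quasi-isometric to planar graphs.
- Constant-factor approximations of the least distortion are known when the targets are trees, outerplanar graphs [CDNRV] or K₂,ₜ-minor-free graphs [ADG1].

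To my knowledge, neither a complete obstruction nor a constant-factor approximation was known for planar targets.

**The obstruction.** Yoon [Y], extending Bestvina, Kapovich and Kleiner [BKK], obstructs coarse embeddings by evaluating the van Kampen class outside the r-neighbourhood of the diagonal; see also [B]. His cycles may vary with r and need not come from a fixed forbidden complex. We apply this idea to arbitrary graphs.

Order V(G) linearly. Put α(x,y) = 1 if x < y and α(x,y) = 0 otherwise. Introduce an unknown λ(v,e) ∈ 𝔽₂ for each vertex v and edge e, and extend α and λ bilinearly to mod 2 chains. Consider the linear system

(VK_r)  α(∂e,∂e′) = λ(∂e,e′) + λ(∂e′,e) for all edges with d(e,e′) ≥ r.

The left side counts crossings when the vertices lie on a convex curve. So (VK_r) is solvable exactly when the van Kampen class vanishes on the complex of unordered pairs of cells at distance at least r. This does not depend on the order. For finite G, it means that G has a drawing in which edges at distance at least r cross evenly.

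Let vk(G) ∈ {1,2,…,∞} be the least r for which (VK_r) is solvable. The Hanani–Tutte theorem [Tu] says that vk(G) = 1 if and only if G is planar.

**Theorem A.** There is an absolute constant C such that

vk(G) − 1 ≤ pd(G) ≤ C·vk(G).

Moreover, G is quasi-isometric to a planar graph if and only if vk(G) < ∞.

For finite G, Gaussian elimination computes vk(G). Since pd(G) ≥ 1, we obtain:

**Corollary B.** The planar distortion of a finite graph can be approximated within an absolute constant factor in deterministic polynomial time.

The method also answers Albrechtsen's question for locally finite graphs, with a linear bound and without excluding K₅.

**Theorem C.** Suppose that the cycle space of G is generated by cycles of length at most κ, and that G has no k-fat K₃,₃. Then G is quasi-isometric to a planar graph, and pd(G) ≤ C·max(κ,k).

We do not prove the full coarse Kuratowski conjecture. For locally finite graphs, Theorem A reduces it to showing that large vk(G) forces a fat K₅ or K₃,₃. Corollary B approximates the value pd(G); we do not claim to construct the embedding in polynomial time. Constants are not optimised.

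## 2. A criterion in terms of cyclic orders

Paths may repeat vertices. Fix a root o and a breadth-first spanning tree. The *level* of v is d(o,v). Let T_v be the tree path from o to v, and let v^t be its vertex of level t.

A *t-branch* is a component B of the subgraph induced on levels ≥ t. Let X_B be its finite set of vertices of level t. Relative to t, the *depth* of v is max(0, t − d(o,v)). The depth of a path is the largest depth of its vertices.

We picture cyclically ordered sets on a circle. Two pairs, possibly degenerate, are *linked* if they share a point or alternate. A map between cyclically ordered sets is *monotone* if its fibres are intervals occurring in the order of their images. Monotone maps compose, preserve linking, and can be drawn by noncrossing arcs in an annulus. A surjection onto a cyclically ordered set is monotone for some order on its domain, which we call a *pullback order*. Its sections are then monotone too.

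**Lemma 1.** Let N ⊂ Z be nonempty finite cyclically ordered vertex sets. Suppose each z ∈ Z is joined to N by an arc whose points in Z all lie within a of z. Then there is a monotone retraction Z → N moving points by at most 2a.

*Proof.* Stop each arc at its first point of N. Between consecutive points n, n′ of N, let z be the last point whose arc runs back to n. Send the points up to z to n, and the rest to n′. ∎

**Lemma 2.** Let A₁,A₂,A₃ and Q₁,Q₂,Q₃ be connected sets, with each triple pairwise at distance at least 9. If d(A_i,Q_j) = 3 for all i,j, then G has a 3-fat K₃,₃.

*Proof.* Use geodesics as the nine edge sets. ∎

**Theorem 3.** Suppose G has no 3-fat K₃,₃. Suppose that every X_B has a cyclic order and that the following hold for an integer c and a nondecreasing Φ: ℕ → ℕ.

- **(O1)** If the ends of two paths P,Q of depth at most k form linked pairs in X_B, then d(P,Q) ≤ Φ(k).
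- **(O2)** If a (t+1)-branch B′ lies in a t-branch B, there is a monotone map X_{B′} → X_B moving points by at most c.

Then there is s = s(c,Φ) with the following property. The vertices of any finite edge set F can be assigned path-connected sets S_v ⊂ ℝ² so that S_u meets S_v if uv ∈ F, and only if d(u,v) ≤ s.

**Proposition 4.** The hypotheses of Theorem 3 hold with absolute c and Φ if either

(i) (VK₃) is solvable, or

(ii) triangles generate the cycle space and G has no 3-fat K₃,₃.

We prove (i) in §3, Theorem 3 in §4, and (ii) in §5. We also need one external result.

**Theorem (Davies [D, Theorem 1.1]).** If S is a finite intersection graph of path-connected subsets of the plane, there is a planar graph H on V(S) with d_S/C₀ ≤ d_H ≤ 162 d_S, where C₀ = 23660800.

*Proof of Theorems A and C.* Suppose G embeds in a planar graph H with distortion D. Represent each edge e by a path γ_e in H of length less than ⌊D⌋+1. Edges at distance at least ⌊D⌋+1 get disjoint paths. Pulling back a solution of (VK₁) from H gives vk(G) ≤ D+1. A quasi-isometry to a planar graph can be made injective by adding pendant vertices, so it too gives vk(G) < ∞.

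For the upper bounds we pass to a power, as in [DHIM]. Let G^r join vertices at distance at most r, and represent each of its edges e by a path γ_e in G of length at most r. Sets at distance at least 3 in G^r remain more than r apart in G after adding these paths.

For Theorem A, take r = vk(G). Then λ(v,γ_e) solves (VK₃) for G^r. For Theorem C, take r = max(κ,k). Then G^r has no 3-fat K₃,₃. Triangles generate its cycle space, because the generating cycles and the paths γ_e span cliques.

In both cases apply Theorem 3 to a ball in G^r, and then apply Davies' theorem. This gives a planar graph on the ball whose edges join vertices at G-distance at most C₀sr, and in which G-neighbours are within 162. By local finiteness, as the radius grows a subsequence converges edge by edge to a planar graph on V(G) with the same properties. Its distortion is at most 162C₀sr. ∎

## 3. From parity to cyclic orders

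Fix a solution λ of (VK₃). By bilinearity, its equation holds for any two 1-chains at distance at least 3.

A 3-fat K₃,₃ would give nine paths in which independent edges are at distance at least 3. Sum the equation over the 18 independent pairs. The λ-terms cancel in pairs, whereas a convex drawing of K₃,₃ has an odd number of crossings. So G has no 3-fat K₃,₃.

### 3.1. A tournament

For distinct x,y define

τ(x,y) = α(x,y) + λ(x,T_y) + λ(y,T_x).

Then τ(x,y) + τ(y,x) = 1. Put

ω(x,y,z) = τ(x,y) + τ(y,z) + τ(z,x),

[x,x′;y,z] = τ(x,y) + τ(x,z) + τ(x′,y) + τ(x′,z).

Replacing x by x′ changes ω(x,y,z) by [x,x′;y,z].

Call paths P,Q *apart* at level t if d(u,w) ≥ 5 + max(depth u, depth w) for all u ∈ P and w ∈ Q.

**Lemma 5.** Suppose an x–x′ path P and a y–y′ path Q are apart at level t, and their ends have level at most t. Then [x,x′;y,y′] = 0.

*Proof.* If u ∈ P were within 2 of T_y, it would be within depth(u)+4 of y. So the equation applies to each of the pairs (P,Q), (P, T_y+T_{y′}) and (T_x+T_{x′}, Q). The sum of these three equations is the assertion. ∎

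Given a finite vertex set X and a *base* ∞ ∈ X, define a tournament on X∖{∞} by x → y when ω(∞,x,y) = 1. We order it by quicksort, as is done for tournaments in [ACN].

A *pivot* of a linearly ordered set is an element p such that z < p ⇔ z → p for every other z in the set. A linear order is *sorted* if it is empty, or has a pivot both of whose sides are sorted. Adding ∞ gives a *sorted cyclic order* on X.

Every nonempty interval of a sorted order has a pivot: descend the recursion until a pivot falls in the interval. A sorted order extends to any finite superset, by inserting new elements as in a binary search tree.

**Lemma 6.** There is an absolute nondecreasing function φ such that every sorted order on X_B satisfies (O1) with φ in place of Φ.

*Proof.* First let S₀ ⊂ S₁ ⊂ S₂ ⊂ S₃ be subsets of X_B∖{∞}. Suppose each z ∉ S_{i+1} has the same relation → to all of S_i. We claim that

(1) no z ∉ S₃ lies between two elements x < x′ of S₀.

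Suppose z does. A pivot p of [x,x′] is either an end or satisfies x → p → x′, so p ∈ S₁. By symmetry assume z < p, and let q be a pivot of [x,z]. Then z → p and q → p. If q ∈ S₂, then z → q, contradicting q < z. If q ∉ S₂, then q → x, contradicting x < q. This proves (1).

Now put a_i = k + 5(6−i), e₀ = 0, e_{i+1} = 2e_i + 3a₀ + 5 and φ(k) = e₆. Let P,Q have depth at most k and ends in X_B, with d(P,Q) > e₆. For 0 ≤ i ≤ 6, consider the vertices of depth at most a_i that are farther than e_i from P. Let W_i be their component containing Q, and put U_i = W_i ∩ X_B. These sets decrease. We claim that

(2) [x,x′;y,y′] = 0 for x,x′ ∈ X_B∖U_i and y,y′ ∈ U_{i+1}.

From x, follow a path in B towards an end of P until it first comes within e_i+a_i of P. Then take a geodesic to P. The vertices before the geodesic are farther than a_i = a_{i+1}+5 from W_{i+1}, since otherwise x ∈ W_i. The remaining vertices, and those of P, have depth at most e_i+2a₀ and are farther than e_i+2a₀+5 from W_{i+1}. Doing the same from x′ gives an x–x′ path that is apart from every path in W_{i+1}. Lemma 5 gives (2).

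If ∞ ∈ U₃, apply (1) to S_i = X_B∖U_i. Otherwise apply it to S_i = U_{6−i}. In each case (2) supplies the hypothesis, and the ends of P and Q are not linked. ∎

### 3.2. Passing to the next level

The next lemma produces an order that is again exactly sorted. This prevents errors from accumulating from level to level.

**Lemma 7.** There are absolute constants h,c₁ with the following property. Let K ⊂ B′ ⊂ B be branches of levels t+1+h, t+1 and t. Put Y = {v^t : v ∈ K} and Y′ = {v^{t+1} : v ∈ K}. For every sorted order on X_B, there are a sorted order on X_{B′} and a monotone map Y′ → Y moving points by at most c₁.

*Proof.* Put A(a) = 4a + 2φ(2a), and define

g = φ(5)+5,  b = 3g+2φ(20)+50,  b₁ = b+A(b),

b₂ = 6b₁,  b₃ = 6b₂,  R = A(b₃),  h = A(R+2).

For each y ∈ Y fix an ascending tree path from y to K, its *column*. Let Σ be the union of K and the columns. Any two points of Y are joined in Σ by their columns and a path in K. Call a pair in X_B *cut* if it is linked with a pair in Y.

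For x ∈ X_B, choose a path Π_x in B from x, stopped at its first vertex within g of Σ. Extend it to a path Γ_x by a shortest path to Σ followed by an ascent of a column to K. For x ∈ Y, take Γ_x to be its column. Comparing levels along the ascent gives

(3) d(Γ_x,y) ≥ (d(Π_x,y) − g)/2 for all y ∈ Y.

Any vertex of Γ_x of positive depth has depth at most g and lies within 2g of Y.

*Claim 1. If {p,x} is cut and u ∈ Π_p is not its last vertex, then d(u,Γ_x) ≥ 6.*

Otherwise follow Π_p to u, cross to Γ_x in at most five steps, and follow Γ_x back to x. This path has depth at most 5 and is farther than g−5 = φ(5) from Σ. That contradicts Lemma 6.

*Claim 2. Let y,z,z′ ∈ Y and d(Π_p,y) ≤ a ≤ b₃. If {p,y} is linked with {z,z′}, then d(y,{z,z′}) ≤ A(a).*

Let w be the first vertex of Π_p within a of y. One of {p,w^t} and {w^t,y} is linked with {z,z′}. Join the first pair along Π_p and down from w, and join the second by a geodesic. All vertices before w are farther than g from Σ, and the others are within 2a of y. By Lemma 6, y is within 2a+φ(2a) of the z–z′ path in Σ. By the choice of h, the nearby vertex lies on the column of z or z′. Descending that column proves the claim.

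An *a-tether* from p to y ∈ Y follows Π_p to a vertex w and then takes a geodesic of length at most a to y. We require all vertices before w to be farther than b from Y.

*Claim 3. Suppose p has an a-tether to y, with b ≤ a ≤ b₂. For i = 1,2, suppose {p,x_i} is cut and d(Π_{x_i},y) > 6a. Then [p,y;x₁,x₂] = 0.*

Join x₁ to x₂ by a path Q through Γ_{x₁}, K and Γ_{x₂}. The vertices before w have depth 0 and are at least 6 from Q, by Claim 1. They are farther than b−2g ≥ g+5 from its vertices of positive depth. The rest of the tether is within a of y, while d(y,Q) ≥ 2a+5 by (3). So Lemma 5 applies.

*Selecting a subset.* Call p *free* if d(Π_p,Y) > b. The *hull* of a subset of X_B∖{∞} is the least interval containing it.

If d(Π_∞,Y) > b₂, put ∞\* = ∞ and let J₀ be the hull of Y. Otherwise ∞ has a b₂-tether to some ∞\* ∈ Y. In that case let J₀ be the hull of the points of Y farther than R from ∞\*. Claim 2 shows that ∞\* ∉ J₀.

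Starting with J₀, process each nonempty interval J as follows. Its ends lie in Y. Choose a pivot p of J.

- If p is free, put p\* = p. The children of J are the hulls of the points of Y∩J on the two sides of p.
- Otherwise let w be the first vertex of Π_p within b of some y ∈ Y. Let z ≤ p ≤ z′ be the nearest points of Y in the order. Then {p,y} is linked with {z,z′}. By Claim 2, p has a b₁-tether to one of z,z′, which we call p\*. The children of J are the hulls, on the two sides of p, of the points of Y∩J farther than R from p\*.

In both cases p\* lies in J, between the children. Let N consist of ∞\* and all the p\*. The process terminates, so every point of Y is within R of N∩Y. Claim 2 also gives the following, for the base as well as for pivots:

(4) if p\* ∈ Y and x lies in an interval created at that step, then d(Π_x,p\*) > b₃.

Let p be the pivot of J, and let x lie in a child of J. Then

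ω(∞,p,x) = ω(∞\*,p,x) = ω(∞\*,p\*,x).

Each equality is trivial or is Claim 3, with a = b₂ and a = b₁ respectively. The required distances come from (4) and the choice of ∞\*. The required pairs are cut by the ends of J₀, of J, and of the child. Hence the induced cyclic order on N is sorted, with base ∞\*.

For x ∈ N, the path Γ_x has depth 0; for free x this follows from (3). Also, distinct y,y′ ∈ N∩Y are more than 20 apart. This follows from (4) unless they lie in the two children of some pivot p. In that case {y,y′} is linked with {p\*,∞\*}. The path through Γ_{p\*}, K and Γ_{∞\*} is farther than 20+φ(20) from y, by (3) and (4). So Lemma 6 excludes d(y,y′) ≤ 20.

*Moving up.* For x ∈ N, let x′ be the first vertex of Γ_x in B′. We claim that the segment of Γ_x from x to x′ is at least 6 from K and from every Γ_z with z ∈ N∖{x}.

If x ∈ Y, the segment is one edge and d(x,Γ_z) ≥ 10. If x is free, the last vertex of Π_x is within g of a vertex of Σ above level t+2g+2. It therefore lies in B′ and comes after x′. The pair {x,z} is cut: either z ∈ Y, or some processed interval contains exactly one of x,z. So Claim 1 applies.

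Replace the points x by the points x′, one at a time. By Lemma 5 at level t+1, no value of ω changes. So the transferred order is sorted. Extend it to a sorted order on X_{B′}.

Every y ∈ Y′ is within R+2 of some x′ with x ∈ N∩Y. Suppose z,z′ ∈ Y′ are linked with {y,x′}. Apply Lemma 6 to a y–x′ geodesic and to a z–z′ path that ascends to K and descends again. This puts z or z′ within A(R+2) of y. So one of the two arcs from y to x′ contains only points of Y′ within A(R+2) of y. Lemma 1 retracts Y′ monotonically onto these points x′. Compose with x′ ↦ x. ∎

*Proof of Proposition 4(i).* Start from the single vertex of level 0 and apply Lemma 7 inductively. Each (t+h)-branch K receives a sorted order on X_B, where B is the t-branch containing K. Give X_K a pullback order under v ↦ v^t.

Extending paths down by h levels and applying Lemma 6 gives (O1) with Φ = φ+2h. Composing with a section gives (O2) with c = c₁+2h. For branches of level less than h, use arbitrary orders and constant maps. ∎

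## 4. Proof of Theorem 3

Put m(a) = a + Φ(a), and define, in this order,

D = Φ(0)+4,  a₁ = 3D+13,  a₂ = 2m(a₁),  E₁ = 200a₂,

E = m(E₁)+2E₁+c²+c+1,  E₂ = 2m(E),  L = m(E₂)+E₂.

Fix a t-branch B. Let ρ be the path metric on G in which edges with both ends at level ≥ t have length 1/L and all other edges have length 1. Then ρ ≤ d ≤ Lρ. A path of ρ-length a starting at level t stays between levels t−a and t+aL. Also ρ(w^t,x) ≤ 2ρ(w,x) for w ∈ B and x ∈ X_B.

Applying (O1) to a ρ-geodesic gives:

(5) Let x,x′ ∈ X_B with ρ(x,x′) ≤ a. Any path of depth at most a whose ends are linked with {x,x′} has a vertex w with ρ(w,x) ≤ m(a).

In particular, the union of two linked pairs of ρ-diameter at most a has ρ-diameter at most m(a)+a.

Let F be a finite set of edges of B. A vertex is *low* if its level is at most t+a₂L, and *high* otherwise. The *pieces* of F are the classes of the equivalence relation on edges generated by sharing a high vertex. The *feet* of a piece are the points v^t for its low vertices v. Any two feet of a piece are joined by an *arch*. This is a path that ascends the tree to a low vertex, crosses the piece with only high interior vertices, and descends the tree.

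### 4.1. Splitting

Closed arcs I₁,I₂ are *complementary* if they are the two arcs between points p,q ∈ X_B. When p = q, one is a point and the other is the whole circle.

A *split* of F is a partition of its pieces into nonempty families F₁,F₂, together with complementary arcs I₁,I₂. We require every foot of F_i outside I_i to be within ρ-distance E₁ of p or q.

**Lemma 8.** Suppose all vertices of F have level at least t+2L. Then F has a split or lies in a single (t+L)-branch.

*Proof.* Suppose neither holds. Then every piece has a foot, and the set Y of all feet has ρ-diameter greater than E₁.

*Step 1: short arcs.* Let x,x′ ∈ Y with ρ(x,x′) ≤ a₁. Suppose two feet of one piece are linked with {x,x′}. The vertex of their arch given by (5) is low, so one of the two feet is within ρ-distance a₂ of x. Hence the feet of a given piece that are farther than a₂ from x all lie on one side of {x,x′}. If different pieces used both sides, we would have a split. So one arc from x to x′ contains only feet within a₂ of x.

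Call an arc with ends in Y *short* if its points in Y have ρ-diameter at most 2a₂. A *k-arc* is a connected union of at most k short arcs. For k ≤ 100 it is a proper arc. The feet within a₁ of a given foot lie in a 2-arc.

Write I^k for the union of an arc I and all k-arcs that meet it. Call Z,Z′ ⊂ Y *k-separated* if Z ⊂ I₁^k and Z′ ⊂ I₂^k for some complementary arcs with ends in Y. A *gap* of a nonempty set Z is a closed arc between consecutive points of Z. We claim:

(6) If Z,Z′ are k-separated with k ≤ 16, then Z′ ⊂ J^{4k} for some gap J of Z.

Let U_p and U_q be the unions of the k-arcs containing the ends p and q. Each is a 2k-arc. If they cover I₂, then Z′ lies in a 4k-arc, and any gap meeting that arc will do. Otherwise I₂∖(U_p∪U_q) is an open arc missing Z, and the gap containing it will do.

*Step 2: pieces C,C′ in different (t+L)-branches have 4-separated feet.* A *contact* is a foot y of C and a foot y′ of C′ joined by a path of ρ-length at most D that does not rise above level t+2L−3.

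Any linked pairs of feet of C and C′ contain a contact. Indeed, by (O1) their arches have vertices within Φ(0) of each other. Both vertices lie below level t+L+Φ(0), since the branches differ. They are therefore on the tree parts of the arches, and we descend from them to the feet.

There are no three contacts (y_i,y_i′) with the y_i pairwise at ρ-distance greater than 2D+13. Otherwise, take tree paths from y_i up to C and from y_i′ up to C′, and define:

- A₁ is C together with the parts of its three tree paths at levels ≥ t+2L, and A₂ is defined likewise from C′;
- A₃ consists of all vertices of level at most t−D−3;
- Q_i consists of the ith contact path, its two tree paths up to level t+2L−3, and T_{y_i} down to level t−D.

Each Q_i is within ρ-distance D+2 of y_i. Lemma 2 gives a 3-fat K₃,₃, a contradiction.

By Step 1, there are at most two disjoint 4-arcs such that each contact lies inside one of them. Collapse each to a point. The images of the two sets of feet share at most two points and contain no four distinct alternating points. So they lie in complementary arcs: unless they are equal, one of them has a point interior to a gap of the other, and then lies entirely in that gap. Undoing the collapse completes Step 2.

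*Step 3.* Call a family of pieces *indivisible* if it has no partition into two nonempty families with 16-separated feet. Choose a maximal indivisible family 𝒜 lying in a single (t+L)-branch, and let Z be its set of feet.

The feet of every piece C ∉ 𝒜 are 16-separated from Z. If C lies in the same branch, this follows from maximality, since a separation of 𝒜∪{C} cannot divide 𝒜. Otherwise, by Step 2 and (6), each member of 𝒜 has its feet in J^{16} for some gap J of the feet of C. Indivisibility forces all members to use the same gap.

By (6), each C ∉ 𝒜 has its feet in J_C^{64} for some gap J_C of Z. Choose a gap J that occurs. Separate the pieces with J_C = J from all the others, including 𝒜. Since 128a₂ ≤ E₁, this is a split, a contradiction. ∎

### 4.2. Routing

Form a weighted graph M_B from B as follows. The original edges have length 1. Add an edge of length L² between x,x′ ∈ X_B whenever there are linked pairs {x,y} and {x′,y′} in X_B, each of ρ-diameter at most E₂. Let δ_B be the path metric of M_B.

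Distinct points of X_B at ρ-distance at most E₂ are adjacent in M_B. The ends of every added edge are at ρ-distance at most L, by (5). Hence d ≤ δ_B. If B′ ⊂ B is a (t+L)-branch, each added edge of M_{B′} can be replaced by a path in B with at most L² edges. Hence

(7) δ_B ≤ δ_{B′} on B′.

**Lemma 9.** Let p,q ∈ X_B with ρ(p,q) ≤ E. Every path in M_B whose ends lie in X_B and are linked with {p,q} has a vertex within δ_B-distance 2L² of p.

*Proof.* Cut the path at its vertices in X_B. Some segment has ends linked with {p,q}.

Suppose it is an added edge xx′. Then one of its two defining pairs is linked with {p,q}, since otherwise all four points would lie on one side. So x or x′ is equal or adjacent to p.

Otherwise the segment lies in B. By (5), it has a vertex w with ρ(w,p) ≤ m(E). Then δ_B(w,w^t) ≤ m(E)L ≤ L² and ρ(w^t,p) ≤ E₂. ∎

Put s₀ = a₂L+L² and s = 2s₀+4L². Place X_B in its cyclic order on the boundary of a disc Δ. A *partial picture* is a finite family of connected sets S_v ⊂ Δ, indexed by vertices of B. Each is a finite union of points and polygonal arcs, and we require:

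- **(P1)** If S_u meets S_v, then δ_B(u,v) ≤ s.
- **(P2)** If x ∈ S_v∩∂Δ, then v is low, x ∈ X_B and ρ(x,v^t) ≤ E.

In (P2) we have δ_B(v,x) ≤ s₀. So intersections on ∂Δ automatically satisfy (P1).

**Lemma 10.** In a partial picture, let v be low and let p ∈ X_B satisfy ρ(p,v^t) ≤ E. If S_v contains p or v^t, we can add a p–v^t arc to S_v and still have a partial picture.

*Proof.* Let Z be the union of the sets S_u with δ_B(u,v) > s. It misses p and v^t. We seek an arc through the interior of Δ that avoids Z.

If there is none, then by plane separation some component of Z contains boundary points y,z on opposite sides of {p,v^t}. This gives a sequence y,u₁,…,u_n,z in which each u_i is farther than s from v in δ_B. Consecutive u_i are within s of each other, and the two end steps have length at most s₀ ≤ s/2.

Join consecutive terms by geodesics in M_B. Every vertex of the resulting path is farther than s/2 from v. It is therefore farther than s/2−s₀ = 2L² from p, contradicting Lemma 9. ∎

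### 4.3. The induction

A *picture* of (B,F) is a partial picture on the vertices of F in which S_u meets S_v for every uv ∈ F, and S_v∩∂Δ = {v^t} for every low v.

It suffices to find a partial picture with the required intersections in which every low S_v touches ∂Δ. Lemma 10 then extends each low S_v to v^t. Afterwards we enlarge the disc and extend S_v radially at v^t only.

We show that every (B,F) has a picture. Use induction on |F|, and then on the largest level in F minus t. The empty case is trivial. By Lemma 8, one of three cases applies.

*Case 1: some edge uv has an end below level t+2L.* Both ends are low, and ρ(u^t,v^t) ≤ 5. Take a picture of F∖{uv}. If u or v is absent, represent it by the point u^t or v^t. Extend S_u to v^t by Lemma 10.

*Case 2: F has a split.* We map the feet of F_i monotonically into I_i, fixing those already there. If ρ(p,q) ≤ m(E₁)+E₁, send all the other feet to p. Otherwise (5) shows that, along the opposite arc, the feet within E₁ of p precede those within E₁ of q. Send these to p and q respectively. No foot moves by more than E.

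Place pictures of F₁ and F₂ in small discs on the two sides of the chord pq. If p = q, use two regions that meet only at p. Connect their feet to the images by noncrossing arcs, and extend each low S_v along the arc at v^t. New pairs of sets meet only on ∂Δ.

*Case 3: F lies in a (t+L)-branch B′.* Compose L maps from (O2) to obtain a monotone map π: X_{B′} → X_B. All but the last c steps have ρ-length at most c/L. So π moves points by at most c+c² in ρ.

Place a picture of (B′,F) inside Δ and draw π by noncrossing arcs. For each v that is low relative to t, extend S_v along the arc at v^{t+L}. Then (P2) holds because E ≥ c²+c+1, and (P1) holds by (7).

This completes the induction. Taking t = 0 and B = G proves Theorem 3. ∎

## 5. Proof of Proposition 4(ii)

Assume that triangles generate the cycle space and that there is no 3-fat K₃,₃.

Each X_B is connected, by a standard cutset argument (compare [Ti]). Indeed, suppose X′ is a component of X_B other than X_B itself. Every triangle has an even number of edges going down from X′. A path in B from X′ to X_B∖X′, closed up through the root, has exactly one. This is a contradiction.

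Let h be a large absolute constant, fixed at the end. Let K be a (t+h)-branch inside a t-branch B, and put Y = {v^t : v ∈ K}. For y ∈ Y, fix a tree path C_y from o through y to K. The *a-band* consists of the levels from t−a to t+a. A vertex of the a-band that is at least a+5 from y is at least 3 from C_y. Below, always 1000 ≤ a ≤ h−9.

**Lemma 11.** Let y₁,y₂,y₃ ∈ Y be pairwise more than 10a apart. No connected set S in the a-band satisfies d(S,y_i) ≤ a and d(S,C_{y_i}) ≥ 3 for all i.

*Proof.* Extend S along a geodesic towards each y_i until it is exactly 3 from C_{y_i}. Let Q_i be the part of C_{y_i} in the (a+6)-band. Apply Lemma 2 to these and to three further sets: S, the vertices of level at most t−a−9, and K together with the parts of the C_{y_i} at levels ≥ t+a+9. ∎

Suppose the points of N ⊂ Y are pairwise more than 10a apart. An *a-link* between n,n′ ∈ N is a connected set in the a-band that is within a of both, and at least 3 from every C_z with z ∈ N. By Lemma 11, it is farther than a from all other points of N. Moreover,

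(8) each n ∈ N has a-links to at most two other points.

Otherwise three links, joined by geodesics to n, would contradict Lemma 11.

**The orders.** Let N_K ⊂ Y be maximal with pairwise distances greater than 10⁴. Consider paths in X_B that stay at least 20 from N_K and whose ends are exactly 20 from two different points of N_K. These are 1000-links, and they connect N_K because X_B is connected. By (8), we can number N_K as n₁,n₂,… so that such a path Z_i links n_i to n_{i+1}. This numbering defines a cyclic order.

Give X_K a pullback order under the map sending x to a point of N_K nearest to x^t. For branches of level less than h, use arbitrary orders and constant maps as before.

For i < j, let W(n_i,n_j) be the union of Z_i,…,Z_{j−1} and geodesics of length 20 joining them to the intermediate points of N_K. It is connected and lies in the 20-band. Lemma 11 gives:

(9) If n,n′,z ∈ N_K are pairwise more than 10a apart, and z is not between n and n′ in the numbering, then d(W(n,n′),z) > a.

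We also have:

(10) If i < j ≤ k < l and a vertex u of W(n_i,n_j) is within 100 of W(n_k,n_l), then j = k and d(u,n_j) ≤ 400.

Indeed, a link from each set then has a vertex, and these two vertices are within 140 of each other. If one is within 200 of a point of N_K, both links are incident with that point, and (10) follows. Otherwise a geodesic between them stays at least 3 from every C_n. Its union with the two links contradicts Lemma 11.

**Lemma 12.** If {n,n′} and {z,z′} are linked in N_K and d(n,n′) ≤ a, then d(n,{z,z′}) ≤ 100a.

*Proof.* Suppose not. The four points alternate in the numbering, so exactly one of n,n′ lies between z and z′. By (9), d(z,z′) ≤ 10a.

Let A₁,A₂ be the balls of radius 11a about n and z. Each of the three sets W between successive points of the four contains a path Q_i with d(Q_i,A₁) = d(Q_i,A₂) = 3. By (10), these paths are pairwise more than 100 apart.

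Choose w_i ∈ Q_i at least 50a from both n and z. Then T_{w_i} stays more than 20a from n and z. Add to Q_i the part of T_{w_i} at levels ≥ t−20. Let A₃ be the union of the parts of the three T_{w_i} at levels ≤ t−23. Lemma 2 gives a contradiction. ∎

**Verification of (O2).** Let K′ ⊂ K be a branch of the next level, and put a = 10⁵. Take a maximal M ⊂ N_{K′} with pairwise distances greater than 30a. For n ∈ M, choose ψ(n) ∈ N_K within 10⁴+1 of n.

If n,n′ are consecutive in M, then W(n,n′) is farther than 2a from the rest of M, by (9) for K′. So it contains an a-link between ψ(n) and ψ(n′), relative to the set ψ(M). Points of ψ(M) that are consecutive in the numbering of N_K are also joined by a-links.

We thus have two Hamiltonian paths in a graph of maximum degree at most two, by (8). They define the same cyclic order up to reversal. Working outwards from the root, reverse the numbering of N_{K′} if necessary, so that ψ is monotone.

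Lemmas 12 and 1 retract N_{K′} monotonically onto M. Composing with ψ gives a monotone map N_{K′} → N_K that moves points by at most c₂ = 10⁹. Pulling back gives (O2).

**Verification of (O1).** Put r₀ = 2c₂², a = r₀² and h = 20a. Let P,Q have depth at most k and linked ends in X_{K₀}, where K₀ has level ℓ. If ℓ < h+k, then d(P,Q) ≤ 2(h+k). Otherwise let K ⊃ K₀ be the branch of level ℓ−k = t+h. It contains P and Q.

Composing the maps above gives a monotone map μ: X_{K₀} → N_K. Join x to μ(x) by a path J_x that descends h levels and then follows the successive images by geodesics. Its length is at most h+(k+1)c₂. Each map between the sets N descends one level and moves points by at most c₂. Therefore, for j ≥ 0,

(11) every vertex of J_x of level at most t+j is within c₂(j+c₂+1) of μ(x).

Suppose d(P,Q) > 2h+2(k+1)c₂+1000a. By Lemma 12 at scale 10a, the images of the four ends are pairwise more than 10a apart. Call them m₁,m₂,m₃,m₄ in order, with m₁,m₃ coming from P, say.

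Let A_i be the ball of radius r₀ about m_i. Form P⁺ by adding to P its two paths J_x, each stopped when it first comes within 3 of its ball. Form Q⁺ likewise. By (11), P⁺ and Q⁺ lie above level t+30 and stay at least 3 from all four balls.

Use {A₁,A₃,Q⁺} and {A₂,A₄,P⁺} as vertex sets, with these nine edge sets:

- four geodesics of length 3, from P⁺ to A₁ and A₃, and from Q⁺ to A₂ and A₄;
- for i = 1,2,3, a minimal A_i–A_{i+1} path in W(m_i,m_{i+1});
- the part of T_{m₁}∪T_{m₄} at levels at most t−r₀;
- a P–Q path in K.

The three paths in the sets W are at least 3 from each other by (10), and from non-incident balls by (9). The part of T_{m₁}∪T_{m₄} is at least 5a from m₂ and m₃. All other required distances follow from the levels, the separation of the m_i, and the bound on d(P,Q). This is a 3-fat K₃,₃, a contradiction. So (O1) holds. ∎
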